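\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\CC{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\cI{{\mathcal I}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\lra{\longrightarrow}
\DeclareMathOperator{\Pic}{Pic}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{clm}[thm]{Claim}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Hartshorne's conjecture for varieties\\ cut out by equations of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bertram, Ein and Lazarsfeld proved that a smooth complex projective variety of dimension $n$ and codimension $c$, cut out by equations of degree at most $d$, is a complete intersection if $n\ge(2d-1)c$. We prove that $n\ge dc$ suffices for every $d\ge3$. Together with the theorem of Ionescu and Russo on quadrics, this shows that for arbitrary $d$ the only exceptions in the range $n\ge dc$ are $Gr(2,5)$ and the spinor tenfold. We also give a criterion in terms of the sum of the $c$ largest degrees of the equations. The main step, which relies on the decomposition theorem, produces a trivial quotient of a semiample vector bundle whose top Chern class vanishes.
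\end{abstract}

\section{Introduction}\label{intro}

A subvariety $X\subset\PP^N$ of codimension $c$ is a complete intersection if its homogeneous ideal is generated by $c$ forms. We work over $\CC$, and $X$ will always be smooth and connected, of dimension $n=N-c$. Hartshorne~\cite{Ha} conjectured that $X$ is a complete intersection whenever $n>2c$. The topological evidence is the theorem of Barth and Larsen~\cite{Ba,La}, which gives
\begin{equation}\label{barth}
H^i(\PP^N;\ZZ)\overset{\sim}{\lra}H^i(X;\ZZ),\qquad i\le n-c.
\end{equation}
The conjecture is known under various assumptions which bound the complexity of $X$ in terms of $n$. Faltings~\cite{Fa} treated varieties defined by at most $N/2$ equations. Fedorov~\cite{Fe} recently treated those of degree less than $n$, proving a conjecture of Barth and Ionescu. For $c=2$ and $n\ge4$ it suffices, by Ran~\cite{Ra}, that $X$ lie on a hypersurface of degree at most $n$.

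Here we bound the degrees of the equations and put no restriction on their number. Suppose that $X$ is the scheme-theoretic intersection of hypersurfaces of degrees
\begin{equation}\label{degrees}
d_1\ge d_2\ge\cdots\ge d_m .
\end{equation}
Two results are known in this setting.
\begin{itemize}
\item[(a)] Bertram, Ein and Lazarsfeld~\cite{BEL} proved that $X$ is arithmetically Cohen--Macaulay if $d_1+\cdots+d_c\le N$, and a complete intersection if $2cd_1\le N$, that is if $n\ge(2d_1-1)c$.
\item[(b)] Ionescu and Russo~\cite{IR} proved that if $d_1=2$ and $n\ge2c$, then $X$ is a complete intersection, or the Grassmannian $Gr(2,5)\subset\PP^9$, or the spinor tenfold $S_{10}\subset\PP^{15}$.
\end{itemize}
Our main result, proved in Section~\ref{mainproof}, essentially removes the factor $2$ which separates the two bounds in~(a).

\begin{thm}\label{main}
Let $X\subset\PP^N$ be a smooth connected variety of dimension $n$ and codimension $c$, cut out scheme-theoretically by hypersurfaces of degrees~\eqref{degrees}. Each of the following conditions implies that $X$ is a complete intersection.
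\begin{itemize}
\item[(1)] $n\ge c\cdot\max\{d_1,3\}$.
\item[(2)] $n\ge4c-2$ and $d_1+\cdots+d_c\le n-c+1$.
\end{itemize}
\end{thm}

For example a smooth variety defined by cubics is a complete intersection if $n\ge3c$, whereas~(a) requires $n\ge5c$. Item~(2) allows a few equations of large degree, for instance one of degree $n/2$ together with any number of cubics when $n\ge8c$. Combining Item~(1) with~(b) we get a statement valid in every degree.

\begin{crl}
A smooth connected variety of dimension $n$ and codimension $c$, cut out scheme-theoretically by equations of degree at most $n/c$, is a complete intersection unless it is $Gr(2,5)\subset\PP^9$ or $S_{10}\subset\PP^{15}$.
\end{crl}

We do not prove Hartshorne's conjecture in general. Even for varieties defined by cubics our argument leaves out the range $2c<n<3c$.

The proof splits the conormal bundle of $X$ by applying Mori theory to its projectivization. This method is classical for bundles of rank two, see~\cite{APW,MOS}. Fedorov~\cite[Proposition~2.1]{Fe} uses~\eqref{barth} and long extremal rays to obtain integer Chern roots, and Lemma~\ref{root} and the first step in Subsection~\ref{splitproof} are versions of that argument. He finds all the roots at once on the complete flag bundle, which has to be Fano. Under our hypotheses it need not be, see Section~\ref{examples}. We find one root at a time, and in order to continue we must realize that root by a quotient line bundle. This is done in Section~\ref{semiample}. The argument refines the one of Bloch and Gieseker~\cite{BG}, who deduced the non-vanishing of the top Chern class of an ample bundle from the hard Lefschetz theorem.

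\section{Chern polynomials and projective bundles}\label{chern}

Cohomology has complex coefficients unless we say otherwise. Let $M$ be a smooth connected projective variety of dimension $n$ with an ample line bundle $\cO_M(1)$, and let $h:=c_1(\cO_M(1))$. Let $E$ be a vector bundle on $M$ of rank $r\le n$. We denote by $\pi\colon\PP(E)\to M$ the bundle of one-dimensional quotients of $E$ and by $\xi$ the class of $\cO_{\PP(E)}(1)$. We write $h$ also for $\pi^*h$.

\begin{dfn}
The bundle $E$ is \emph{$h$-integral} if $c_i(E)=e_ih^i$ with $e_i\in\ZZ$ for $0\le i\le r$. In that case we set
\begin{equation}
p_E(x,y):=\sum_{i=0}^r(-1)^ie_ix^{r-i}y^i .
\end{equation}
\end{dfn}

If $E$ is $h$-integral then so is every twist $E(a)$. By Whitney's formula, so are the kernel of a surjection $E\to\cO_M(a)$ and the quotient of $E$ by a subbundle $\cO_M(a)$. We have
\begin{equation}\label{grothendieck}
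p_E(\xi,h)=0,\qquad c_r(E(-a))=(-1)^rp_E(a,1)\,h^r .
\end{equation}
In the rest of this section $E$ is $h$-integral.

\begin{lmm}\label{divide}
Let $G(x,y)$ be a homogeneous polynomial of degree $k\le n$. If $G(\xi,h)=0$ in $H^{2k}(\PP(E))$, then $p_E$ divides $G$.
\end{lmm}

\begin{proof}
The polynomial $p_E$ is monic in $x$, so we may divide $G$ by it. The remainder $\sum_{j<r}g_jx^jy^{k-j}$ vanishes at $(\xi,h)$. The classes $1,\xi,\dots,\xi^{r-1}$ are a basis of $H^*(\PP(E))$ over $H^*(M)$, and $h^{k-j}\ne0$ because $k\le n$. Hence every $g_j$ is zero.
\end{proof}

\begin{lmm}\label{root}
Let $a\in\QQ$, and let $Y\subset\PP(E)$ be an irreducible closed subvariety on which $\xi-ah$ is numerically trivial. Then $\pi|_Y$ is finite. If $\dim Y\ge r$ then $p_E(a,1)=0$.
\end{lmm}

\begin{proof}
The class $\xi-ah$ is positive on curves contracted by $\pi$. Thus $\pi|_Y$ is finite and $h|_Y$ is ample. If $k:=\dim Y\ge r$, then
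\[
0=\int_Yp_E(\xi,h)\,h^{k-r}=p_E(a,1)\int_Yh^k ,
\]
and the last integral is positive.
\end{proof}

The next lemma is needed only for Item~(2) of Theorem~\ref{main}.

\begin{lmm}\label{discard}
Let $\bigoplus_{j\in J}\cO_M(-d_j)\to E$ be a surjection. Let $J'\subset J$ be a subset such that $c_r(E(d_j))\ne0$ for all $j\in J'$. Let $\Sigma\subset M$ be the closed set where the summands indexed by $J\setminus J'$ fail to generate $E$. Then $\Sigma$ is empty or
\begin{equation}
\dim\Sigma\le|J'|+r-2 .
\end{equation}
\end{lmm}

\begin{proof}
The $j$-th summand defines a section $g_j$ of $\cO_{\PP(E)}(1)\otimes\pi^*\cO_M(d_j)$. The $g_j$ with $j\in J$ have no common zero, and $\Sigma$ is the image of the common zero set of the $g_j$ with $j\notin J'$. Let $Y_0$ be an irreducible component of that zero set, and write $J'=\{j_1,\dots,j_b\}$.

If $Y_{k-1}$ has been defined and $g_{j_k}$ vanishes somewhere on it, let $Y_k$ be an irreducible component of the zero set of $g_{j_k}|_{Y_{k-1}}$. Then $\dim Y_k\ge\dim Y_{k-1}-1$. Since the $g_j$ have no common zero, we reach some $k\le b$ for which $g_{j_k}$ vanishes nowhere on $Y_{k-1}$. The class $\xi+d_{j_k}h$ is then trivial on $Y_{k-1}$. Lemma~\ref{root} and~\eqref{grothendieck} give $\dim Y_{k-1}\le r-1$, and hence $\dim Y_0\le(b-1)+(r-1)$.
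\end{proof}

\section{Semiample bundles with vanishing top Chern class}\label{semiample}

A vector bundle $E$ is \emph{semiample} if some positive power of $\cO_{\PP(E)}(1)$ is globally generated. This does not provide any section of $E$ itself. We will prove the following result.

\begin{prp}\label{quotient}
Let $M$ be a Fano manifold of dimension $n$, and let $E$ be an $h$-integral bundle on $M$ of rank $r\ge2$. Suppose that
\begin{equation}\label{range}
n\ge2r-1,\qquad H^{2i}(M)=\CC h^i\quad\text{for }0\le i\le r-1 .
\end{equation}
If $E$ is semiample and $c_r(E)=0$, then there exists a surjection $E\to\cO_M$.
\end{prp}

Let $P:=\PP(E)$ and $D:=\dim P=n+r-1$. By hypothesis there are a surjective morphism $\varphi\colon P\to B$ to a projective variety and an ample rational class $\eta$ on $B$ such that $\xi=\varphi^*\eta$. We will show that $\varphi$ has a fiber of dimension $n$, and then that such a fiber yields a section of $\pi$.

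We use the decomposition theorem and the hard Lefschetz theorem in the following form, see~\cite[6.2.5 and 6.2.10]{BBD} or~\cite{dCM}. There is an isomorphism
\begin{equation}\label{decomposition}
R\varphi_*\CC_P[D]\cong\bigoplus_\alpha IC_{S_\alpha}(L_\alpha)[-i_\alpha].
\end{equation}
The sum is finite, each $S_\alpha\subset B$ is an irreducible closed subvariety, and $L_\alpha$ is a non-zero local system on a dense smooth open subset of $S_\alpha$. On that subset the intersection complex equals $L_\alpha[\dim S_\alpha]$. Furthermore the maps
\begin{equation}\label{lefschetz}
\eta^j\colon H^{-j}(B,IC_{S_\alpha}(L_\alpha))\lra H^{j}(B,IC_{S_\alpha}(L_\alpha)),\qquad j\ge0,
\end{equation}
are isomorphisms.

\begin{clm}\label{bigfiber}
Some fiber of $\varphi$ has dimension at least $n$.
\end{clm}

\begin{proof}
Since $c_r(E)=0$ we may write
\begin{equation}
p_E(x,y)=x^\sigma q(x,y),\qquad 1\le\sigma\le r,\qquad x\nmid q .
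\end{equation}
Let $\beta:=q(\xi,h)\in H^{2r-2\sigma}(P)$. We have $\xi^\sigma\beta=0$ by~\eqref{grothendieck}, and $\beta\ne0$ by Lemma~\ref{divide}.

The decomposition of $H^*(P)$ given by~\eqref{decomposition} is compatible with multiplication by $\eta$. Choose a summand $IC_S(L)[-i]$ in which $\beta$ has a non-zero component. This component lies in $H^{2r-2\sigma-D-i}(B,IC_S(L))$ and is killed by $\eta^\sigma$. By~\eqref{lefschetz}, multiplication by $\eta^\sigma$ is injective in all degrees $\le-\sigma$. Therefore $2r-2\sigma-D-i\ge1-\sigma$, that is
\begin{equation}\label{shift}
-i\ge n-r+\sigma .
\end{equation}

The complex $R\varphi_*\CC_P[D]$ is Verdier self-dual, so it also has $IC_S(L^\vee)[i]$ as a direct summand. Let $s:=\dim S$, let $b\in S$ be a general point, and let $f:=\dim\varphi^{-1}(b)$. The stalk of $IC_S(L^\vee)[i]$ at $b$ is non-zero in degree $-s-i$. By proper base change $H^{D-s-i}(\varphi^{-1}(b))\ne0$. Thus $2f\ge D-s-i$, and~\eqref{shift} gives
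\begin{equation}\label{fiberbound}
2f+s\ge2n+\sigma-1 .
\end{equation}
It suffices to prove that $s\le\sigma-1$.

Let $Z$ be an irreducible component of $\varphi^{-1}(S)$ which dominates $S$ and has dimension $s+f$. Let $z:=D-s-f$ be its codimension. Inequality~\eqref{fiberbound} implies that $s+f\ge n$, and hence $z\le r-1$. By~\eqref{range} and the projective bundle formula we may write
\[
[Z]=G(\xi,h)
\]
with $G$ homogeneous of degree $z$. Since $\varphi(Z)=S$ has dimension $s$ and $\eta$ is ample,
\begin{equation}\label{nilpotent}
\xi^{s}\,[Z]\ne0,\qquad\xi^{s+1}[Z]=0 .
\end{equation}
From~\eqref{fiberbound} and $s+f\le D$ we get $f\ge n-r+\sigma$. It follows that
\[
\deg(x^{s+1}G)=n+r-f\le2r-\sigma\le n .
\]
Hence Lemma~\ref{divide} applies, and $x^\sigma q$ divides $x^{s+1}G$. As $q$ is prime to $x$, it divides $G$. If we had $s\ge\sigma$ then $p_E$ would divide $x^sG$, and so $\xi^s[Z]=0$, contradicting~\eqref{nilpotent}. Thus $s\le\sigma-1$.
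\end{proof}

Let $F$ be an irreducible component of a fiber of $\varphi$ with $\dim F\ge n$. By Lemma~\ref{root} the map $\pi|_F$ is finite, so $\dim F=n$ and $\pi(F)=M$. Let $\widetilde F$ be the normalization of $F$ and let $\rho\colon\widetilde F\to M$ be the induced finite map.

\begin{clm}\label{section}
The map $\rho$ is an isomorphism.
\end{clm}

\begin{proof}
A Fano manifold is simply connected and contains a free rational curve, see~\cite{De}. The deformations of such a curve give a smooth variety $T$ and a smooth morphism $\PP^1\times T\to M$. Let $g\colon\PP^1\to M$ correspond to a general point of $T$, and let
\[
C:=\PP^1\times_M\widetilde F .
\]
The scheme $(\PP^1\times T)\times_M\widetilde F$ is smooth over $\widetilde F$, hence normal. Therefore its general fiber $C$ over $T$ is a smooth curve, possibly disconnected. The image of $g$ meets the dense open subset of $M$ over which $\rho$ is \'etale and $\widetilde F\to F$ is an isomorphism. Thus $C\to\PP^1$ has degree $\deg\rho$, and each component of $C$ maps birationally onto a curve of $\xi$-degree zero in $\PP(g^*E)$.

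Since $E$ is nef we have $g^*E\cong\cO_{\PP^1}^k\oplus A$, where $A$ is a sum of line bundles of positive degree. On a finite cover of $\PP^1$ there is no non-zero map from the pull-back of $A$ to a line bundle of degree zero. It follows that the curves of $\xi$-degree zero are the constant sections of $\PP(\cO_{\PP^1}^k)=\PP^1\times\PP^{k-1}$. Hence $C$ is a disjoint union of $\deg\rho$ copies of $\PP^1$, each of degree one over $\PP^1$.

Every point of $g(\PP^1)$ therefore has $\deg\rho$ distinct preimages in $\widetilde F$, so $g(\PP^1)$ misses the branch locus of $\rho$. By purity the branch locus is empty or a divisor. Since $H^2(M)=\CC h$, a non-zero effective divisor meets every curve. Thus $\rho$ is \'etale, and it is an isomorphism because $M$ is simply connected.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{quotient}]
By Claim~\ref{section} the map $M\cong\widetilde F\to P$ is a section of $\pi$ on which $\xi$ is numerically trivial. It corresponds to a surjection from $E$ to a numerically trivial line bundle. On a Fano manifold such a line bundle is trivial.
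\end{proof}

\section{Split conormal bundles}\label{conormal}

Let $X\subset\PP^N$ be as in Section~\ref{intro}, with ideal sheaf $\cI$ and normal bundle $\cN$. The following is a special case of a criterion of Faltings~\cite{Fa}. We include the proof, which is short in this case.

\begin{prp}\label{faltings}
Suppose that $X$ is Fano, that $\Pic X$ is generated by $\cO_X(1)$, and that $n\ge c\ge2$. If $\cN^\vee$ is an iterated extension of line bundles, then $X$ is a complete intersection.
\end{prp}

\begin{proof}
Kodaira vanishing gives
\begin{equation}\label{kodaira}
H^1(\cO_X(t))=0\qquad\text{for all }t\in\ZZ .
\end{equation}
Hence $\cN^\vee\cong\bigoplus_{i=1}^c\cO_X(-a_i)$. We have $a_i\ge1$ because $\cN(-1)$ is globally generated. Let
\[
\Gamma_t:=\varprojlim_kH^0\bigl((\cO_{\PP^N}/\cI^k)(t)\bigr).
\]
The sheaf $\cI^k/\cI^{k+1}=\mathrm{Sym}^k\cN^\vee$ is a sum of line bundles $\cO_X(b)$ with $b\le-k$. Thus $\Gamma_0=\CC$, and by~\eqref{kodaira} the maps of the inverse system are surjective.

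The partial derivative $\partial_j$ with respect to the homogeneous coordinate $x_j$ sends $\cI^{k+1}(t)$ to $\cI^k(t-1)$. It therefore defines a map $\Gamma_t\to\Gamma_{t-1}$, and Euler's identity $t\gamma=\sum_jx_j\partial_j\gamma$ holds for $\gamma\in\Gamma_t$. By induction on $t\ge0$, every element of $\Gamma_t$ is the image of a form of degree $t$.

In particular the section of $(\cI/\cI^2)(a_i)$ given by the $i$-th summand lifts to a form $F_i\in H^0(\cI(a_i))$. By Nakayama's lemma the scheme $V(F_1,\dots,F_c)$ coincides with $X$ in a neighborhood of $X$. Each of its irreducible components has dimension at least $n\ge c$, and hence meets $X$. So $V(F_1,\dots,F_c)=X$.
\end{proof}

We will also use the following standard fact.

\begin{lmm}\label{hyperplane}
If a smooth transversal linear section of $X$ of positive dimension is a complete intersection, then so is $X$.
\end{lmm}

\begin{proof}
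By induction we may assume that the section is $X'=X\cap H$, where $H$ is a hyperplane. Consider the sequence
\[
0\to\cI(t-1)\to\cI(t)\to\cI_{X'/H}(t)\to0 .
\]
We have $H^1(\cI_{X'/H}(t))=0$ for all $t$, and $H^1(\cI(t))=0$ for $t<0$. Hence $H^1(\cI(t))=0$ for all $t$. The $c$ equations of $X'$ thus lift to $X$, and the lifts generate the ideal of $X$ by the graded Nakayama lemma.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{mainproof}

Both items will be deduced from a splitting theorem.

\begin{thm}\label{splitting}
Let $M$ be a Fano manifold of dimension $n$ whose Picard group is generated by $\cO_M(1)$, and write $-K_M=\iota h$. Let $E$ be a nef $h$-integral bundle of rank $r$ on $M$ with $c_1(E)=eh$. If~\eqref{range} holds and
\begin{equation}\label{length}
\iota-e\ge r+1,
\end{equation}
then $E$ is a direct sum of line bundles.
\end{thm}

We postpone the proof to Subsection~\ref{splitproof} and first derive Theorem~\ref{main}. We may assume that $c\ge2$. Under either hypothesis we have $n\ge3c$, so~\eqref{barth} gives
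\begin{equation}\label{scalar}
\Pic X=\ZZ\,\cO_X(1),\qquad H^{2i}(X;\ZZ)=\ZZ h^i\quad\text{for }i\le c .
\end{equation}
In particular every bundle on $X$ of rank at most $c$ is $h$-integral. Write $c_1(\cN)=\nu h$, so that $-K_X=(N+1-\nu)h$. The equations of $X$ define a surjection
\begin{equation}\label{equations}
\bigoplus_{j=1}^m\cO_X(-d_j)\lra\cN^\vee .
\end{equation}

Assume the hypothesis of Item~(1) and let $E:=\cN^\vee(d_1)$. This bundle is globally generated by~\eqref{equations}, so $e=cd_1-\nu\ge0$. With $\iota=N+1-\nu$ we get
\[
\iota-e=N+1-cd_1\ge c+1 .
\]
Thus $X$ is Fano and Theorem~\ref{splitting} applies to $E$. By Proposition~\ref{faltings}, $X$ is a complete intersection. This proves Item~(1).

\begin{rmk}
{\rm The equations were used only to know that $E$ is nef. So $X$ is a complete intersection as soon as $\cN^\vee(d)$ is nef for an integer $d$ with $3\le d\le n/c$.}
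\end{rmk}

\subsection{Equations of unequal degrees}

Assume the hypothesis of Item~(2). Let $b$ be the number of indices $j$ with $d_j>d_c$, so that $b\le c-1$. We will remove the first $b$ equations. Some of them will give line subbundles, and the others will become redundant on a linear section.

Consider the pairs $(I,K)$, where $I\subset\{1,\dots,b\}$ and $K$ is a quotient bundle of $\cN^\vee$, with the following two properties.
\begin{itemize}
\item[(i)] The kernel of $\cN^\vee\to K$ is an iterated extension of the line bundles $\cO_X(-d_i)$ with $i\in I$, each index occurring once.
\item[(ii)] The summands of~\eqref{equations} with $j\notin I$ generate $K$.
\end{itemize}
One such pair is $(\emptyset,\cN^\vee)$. Choose one with $|I|$ maximal, and let
\[
r:=\operatorname{rk}K=c-|I|,\qquad J':=\{1,\dots,b\}\setminus I .
\]
Note that $|J'|=r-(c-b)\le r-1$.

\begin{clm}\label{noroots}
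We have $c_r(K(d_j))\ne0$ for every $j\in J'$.
\end{clm}

\begin{proof}
Suppose not, and let $i$ be the smallest element of $J'$ such that $c_r(K(d_i))=0$. Then $r\ge2$, and at most $r-2$ elements of $J'$ are smaller than $i$. Apply Lemma~\ref{discard} to the set of these elements. It shows that the summands with $j\ge i$ and $j\notin I$ generate $K$ outside a closed set $\Sigma$ of dimension at most $2r-4$.

Let $g_j\in H^0(K(d_j))$ be the section given by the $j$-th summand. Let $V\subset H^0(K(d_i))$ be the space of sections
\[
v=\sum_{j\ge i,\ j\notin I}A_jg_j ,
\]
where $A_j$ is a form of degree $d_i-d_j\ge0$. Then $V$ generates $K(d_i)$ outside $\Sigma$. Let $X''$ be a general linear section of $X$ of codimension $2r-3$, so that $X''\cap\Sigma=\emptyset$, and let $v\in V$ be general.

The zero scheme of $v|_{X''}$ is empty or of pure codimension $r$, and its class is $c_r(K(d_i))|_{X''}=0$. Hence it is empty. If $v$ had zeros on $X$, they would form a set of dimension at least $n-r\ge2r-3$, which would meet $X''$. So $v$ vanishes nowhere, and defines a subbundle $\cO_X(-d_i)\subset K$.

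The coefficient $A_i$ is a non-zero constant. Therefore $K/\cO_X(-d_i)$ is generated by the summands with $j\notin I\cup\{i\}$. This contradicts the maximality of $|I|$.
\end{proof}

Let $X'\subset\PP^{N-t}$ be a general linear section of $X$ of codimension
\[
t:=|J'|+r-1\le2c-2 .
\]
Its normal bundle is $\cN|_{X'}$, and $\dim X'\ge2c$ because $n\ge4c-2$. By~\eqref{scalar} and the Lefschetz hyperplane theorem, $\Pic X'$ is generated by $\cO_{X'}(1)$ and~\eqref{range} holds for $X'$.

By Claim~\ref{noroots} and Lemma~\ref{discard}, the summands with $j>b$ generate $K|_{X'}$. Their degrees $d_j$ are at most $d_c$, so $E:=K(d_c)|_{X'}$ is globally generated. It is $h$-integral, being the restriction of an $h$-integral bundle. We have $c_1(E)=eh$ and $-K_{X'}=\iota h$ with
\[
e=rd_c-\nu+\sum_{i\in I}d_i\ge0,\qquad\iota=N+1-t-\nu .
\]
Since $d_j\ge d_c+1$ for $j\in J'$,
\[
d_1+\cdots+d_c\ge\sum_{i\in I}d_i+rd_c+|J'| .
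\]
It follows that
\[
\iota-e\ge N+2-r-(d_1+\cdots+d_c)\ge2c+1-r\ge r+1 .
\]
Thus $X'$ is Fano, and $E$ splits by Theorem~\ref{splitting}. By~(i) the conormal bundle of $X'$ is an iterated extension of line bundles. Proposition~\ref{faltings} shows that $X'$ is a complete intersection, and so is $X$ by Lemma~\ref{hyperplane}. This proves Item~(2).

\subsection{Proof of Theorem~\ref{splitting}}\label{splitproof}

Besides the cone, contraction and base-point-free theorems we need the following consequence of the Ionescu--Wi\'sniewski inequality~\cite[Theorem~1.1]{Wi}. Let $R$ be a $K$-negative extremal ray of a smooth projective variety, and suppose that $-K\cdot C\ge\ell$ for every rational curve $C$ with class in $R$. Then the contraction of $R$ has a fiber of dimension at least $\ell-1$.

We argue by induction on $r$, the case $r=1$ being trivial. Let $r\ge2$ and $P:=\PP(E)$. The Picard number of $P$ is two. Its nef cone is spanned by $h$ and $\xi-ah$ for a real number $a$, and $a\ge0$ because $E$ is nef. We have
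\begin{equation}\label{canonical}
-K_P=r(\xi-ah)+(\iota-e+ra)h .
\end{equation}
Both coefficients are positive, so $P$ is Fano.

Let $R$ be the extremal ray on which $\xi-ah$ vanishes. It is generated by a rational curve, and hence $a\in\QQ$. Every curve $C$ with class in $R$ has $h\cdot C\ge1$. By~\eqref{length} and~\eqref{canonical} it satisfies $-K_P\cdot C\ge r+1$. The contraction of $R$ therefore has a fiber of dimension at least $r$, and $\xi-ah$ is numerically trivial on it. Lemma~\ref{root} gives $p_E(a,1)=0$. Since $p_E(x,1)$ is monic with integer coefficients, $a$ is an integer.

The bundle $E(-a)$ is semiample, by the base-point-free theorem on the Fano manifold $P$. Its top Chern class vanishes by~\eqref{grothendieck}. Proposition~\ref{quotient} now gives an exact sequence of vector bundles
\begin{equation}\label{peel}
0\to E'\to E\to\cO_M(a)\to0 .
\end{equation}

We check that $E'(-a)$ is nef. Let $g\colon C\to M$ be a map from a smooth projective curve and let $L$ be a quotient line bundle of $g^*E'(-a)$. Pushing out~\eqref{peel} we get a quotient of $g^*E(-a)$ which is an extension of $\cO_C$ by $L$. Its degree is $\deg L$, and it is non-negative because $E(-a)$ is nef.

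Since $a\ge0$, the bundle $E'$ is nef as well. It is $h$-integral of rank $r-1$ with $c_1(E')=(e-a)h$, so it satisfies the hypotheses of the theorem. By induction it is a direct sum of line bundles. Kodaira vanishing gives $H^1(\cO_M(t))=0$ for all $t$, and hence~\eqref{peel} splits. This finishes the proof of Theorem~\ref{splitting}, and with it that of Theorem~\ref{main}.\qed

\section{Examples}\label{examples}

\subsection{The two quadratic exceptions}

Let $X$ be $Gr(2,5)\subset\PP^9$ or $S_{10}\subset\PP^{15}$, and let $E=\cN^\vee(2)$. This bundle is globally generated, and $(\iota,e,r)$ equals $(5,1,3)$ and $(8,2,5)$ respectively. In both cases $n\ge2r-1$, and~\eqref{length} holds with equality. What fails is the assumption on cohomology: $H^4(Gr(2,5))$ and $H^6(S_{10})$ have dimension two. Thus the number $3$ in Item~(1) of Theorem~\ref{main} cannot be replaced by $2$.

On $S_{10}$ the bundle $E$ is the dual of the tautological bundle of maximal isotropic subspaces of $\CC^{10}$. Pairing with a non-isotropic vector gives a nowhere vanishing section, so $c_5(E)=0$. On the other hand $E$ is an irreducible homogeneous bundle and has no trivial quotient. Hence Proposition~\ref{quotient} also fails without its cohomological assumptions.

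\subsection{A flag bundle which is not Fano}

Let $c\ge8$ be even, and let $X\subset\PP^{4c}$ be a smooth complete intersection of $c/2$ quadrics and $c/2$ cubics. It satisfies Item~(1) of Theorem~\ref{main}, and $-K_X=(3c/2+1)h$. Each ordering of the summands of $\cN$ defines a section of the complete flag bundle of $\cN$. For a suitable ordering the anticanonical class of the flag bundle restricts on that section to
\[
\Bigl(\frac{3c}{2}+1-\frac{c^2}{4}\Bigr)h ,
\]
which is negative. Thus the flag bundle is not Fano, although each of the projective bundles used in Subsection~\ref{splitproof} is.

\begin{thebibliography}{MOS}

\bibitem[APW]{APW} V.~Ancona, T.~Peternell, J.~Wi\'sniewski, \emph{Fano bundles and splitting theorems on projective spaces and quadrics}, Pacific J. Math. 163 (1994), 17--42.

\bibitem[Ba]{Ba} W.~Barth, \emph{Transplanting cohomology classes in complex-projective space}, Amer. J. Math. 92 (1970), 951--967.

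\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BEL]{BEL} A.~Bertram, L.~Ein, R.~Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. 4 (1991), 587--602.

\bibitem[BG]{BG} S.~Bloch, D.~Gieseker, \emph{The positivity of the Chern classes of an ample vector bundle}, Invent. Math. 12 (1971), 112--117.

\bibitem[dCM]{dCM} M.~A.~de Cataldo, L.~Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 693--750.

\bibitem[De]{De} O.~Debarre, \emph{Higher-dimensional algebraic geometry}, Universitext, Springer, 2001.

\bibitem[Fa]{Fa} G.~Faltings, \emph{Ein Kriterium f\"ur vollst\"andige Durchschnitte}, Invent. Math. 62 (1981), 393--401.

\bibitem[Fe]{Fe} T.~Fedorov, \emph{On projective varieties of degree less than their dimension}, arXiv:2612.15357.

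\bibitem[Ha]{Ha} R.~Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. 80 (1974), 1017--1032.

\bibitem[IR]{IR} P.~Ionescu, F.~Russo, \emph{Manifolds covered by lines and the Hartshorne conjecture for quadratic manifolds}, Amer. J. Math. 135 (2013), 349--360.

\bibitem[La]{La} M.~E.~Larsen, \emph{On the topology of complex projective manifolds}, Invent. Math. 19 (1973), 251--260.

\bibitem[MOS]{MOS} R.~Mu\~noz, G.~Occhetta, L.~Sol\'a Conde, \emph{On rank 2 vector bundles on Fano manifolds}, arXiv:1104.1490.

\bibitem[Ra]{Ra} Z.~Ran, \emph{On projective varieties of codimension 2}, Invent. Math. 73 (1983), 333--336.

\bibitem[Wi]{Wi} J.~Wi\'sniewski, \emph{On contractions of extremal rays of Fano manifolds}, J. Reine Angew. Math. 417 (1991), 141--157.

\end{thebibliography}
\end{document}
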